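# A linear bound for the regularity of toric varieties and for the stabilization of sumsets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ideal of any projective toric variety of dimension $d$, degree $D\ge2$ and codimension $c$ has regularity at most $(d+1)\min\{D-1,\,4(D-c)\}$. The variety need not be smooth, normal or simplicial. It follows that the regularity is less than $2D^2$ in every dimension. It also follows that the iterated sumsets of a finite subset of $\mathbb Z^d$ stabilize, in size and in structure, after a number of steps linear in the volume of the convex hull. This settles the order of growth in a problem of Granville, Smith and Walker.

## 1. Introduction

Let $A_0\subset\mathbb Z^d$, $d\geq 1$, be a finite set whose differences generate $\mathbb Z^d$. Let $P$ be its convex hull, let $V$ be the set of vertices of $P$, and put
$$n=|A_0|,\qquad c=n-d-1,\qquad D=d!\operatorname{vol}(P).$$
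We assume $D\ge2$, which is equivalent to $c\ge1$.

Place $A_0$, $V$ and $P$ at height one in $\mathbb R^{d+1}$, and write $A=A_0\times\{1\}$. Let $\Lambda=\mathbb Z^{d+1}$, $B=\mathbb NA$ and $C=\mathbb R_{\ge0}A$ be the lattice, monoid and cone generated by $A$. The *degree* $|x|$ of a vector is its last coordinate.

For a field $K$, let $S=K[X_a:a\in A]$, with maximal ideal $\mathfrak m=(X_a:a\in A)$. Write $R=K[B]=S/I$. The toric ideal $I$ defines a projective toric variety of dimension $d$, codimension $c$ and degree $D$. Every standard graded toric ideal without linear forms arises in this way.

### Previous results

**Regularity.** The Eisenbud–Goto conjecture [EG] predicts $\operatorname{reg}I\le D-c+1$. For general prime ideals it is false, and there is no polynomial bound in the degree [MP]. For toric ideals it is open. Known cases include curves [GLP] and codimension two [PS]. When $P$ is a simplex, it is also known for smooth varieties [HH], and for varieties with one singular point and $d\geq3$ [GGG].

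Bounds of order $dD$ were known when $P$ is a simplex (Hoa and Stückrad [HS]), and for smooth varieties in characteristic zero (Mumford [BM]). For arbitrary toric ideals the best bounds were
$$\operatorname{reg}I\le \tfrac12\,ncD\qquad\text{and}\qquad\operatorname{reg}I\le D^D(D-1).$$
The first is due to Sturmfels (see [St] and [PS, (7.2)]). It can be cubic in $D$ even for fixed $d$. The second, which involves the degree alone, is due to Caviglia and Hilmer [CH].

**Sumsets.** Let $kA_0$ be the set of sums of $k$ elements of $A_0$. Khovanskii [Kh] proved that $|kA_0|$ is a polynomial in $k$ from some threshold $N_{\rm Kh}$ on. Granville and Shakan [GS] proved that, from some threshold $N_{\rm Str}$ on,
$$kA_0=\bigcap_{v\in V}\bigl(kv+\mathbb N(A_0-v)\bigr).\tag{1}$$
For $d=1$, Granville and Walker [GW] proved the sharp bound $N_{\rm Str}\le D-c$. Bounds linear in $D$ were known for simplices [CG, GShW]. For general sets, Granville, Smith and Walker [GSmW] proved
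$$N_{\rm Kh}\le n^2\Delta-n+1,\qquad N_{\rm Str}\le(d+1)(|V|-d)D^2,$$
together with refinements depending on the shape of $A_0$. Here $\Delta$ is the largest normalized volume of a simplex with vertices in $A_0$, which is comparable to $D$ for fixed $d$. They guessed that a bound like $N_{\rm Str}\le D$ holds, and similarly for $N_{\rm Kh}$.

### New results

Throughout, put
$$g=\min\{D-1,\ 4(D-c)\}.$$

**Theorem A.** *Over any field, $\operatorname{reg}I\le(d+1)g$.*

**Theorem B.** *Over any field, $\operatorname{reg}I\le(2D-1)(D-1)$.*

**Theorem C.** *Both $N_{\rm Kh}$ and $N_{\rm Str}$ are at most $(d+1)g-1$. In particular, both are less than $(d+1)!\operatorname{vol}(P)$.*

Theorem A improves Sturmfels' bound whenever $c\ge2$. It shows that the Eisenbud–Goto conjecture holds for all projective toric varieties up to a factor $4(d+1)$.

For each fixed $d$, the linear growth in Theorems A and C is best possible. For regularity, take cones over the plane curve given by $\{0,1,D\}$, which have $\operatorname{reg}I=D$. For sumsets, take
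$$A_0=\{0,1,b-1,b\}\times\{0,1\}^{d-1},\qquad b\ge4.$$
The right side of (1) is then $kP\cap\mathbb Z^d$, but $(b-2,0,\dots,0)\notin(b-3)A_0$. So both thresholds are at least $b-2=D/d!-2$.

We do not remove the factor $d+1$. The exact toric Eisenbud–Goto conjecture and the exact inequality $N_{\rm Str}\le D$ remain open.

All three theorems rest on the following result, in which the dimension does not appear.

**Theorem D.**

1. *If $v\in V$, $x\in B$ and $x-gv\in C$, then $x-v\in B$.*
2. *In a binomial of $I$ that does not lie in $\mathfrak mI$, every variable has exponent at most $D$.*

Both parts are sharp for $A_0=\{0,1,D\}$, where $g=D-1$. For part 1, take $v=(0,1)$ and $x=(D-1,D-1)$: then $x-(D-2)v\in C$ but $x-v\notin B$. For part 2, note that $I=(X_1^D-X_0^{D-1}X_D)$.

### Method

We start from the argument of Granville and Walker [GW], which builds on [GS]. They take a minimal representation of an integer and apply the pigeonhole principle to its partial sums modulo $D$. A coincidence allows a block of summands to be exchanged for a better one.

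For a simplex, the residues are replaced by a group of order $D$. A general polytope has no such group. We use instead $D$ lattice-coset points in the parallelepipeds of a triangulation, with an operation of addition with carry. Hall's theorem decides in which order to add the summands, and a volume inequality controls the case in which Hall's condition fails. A homotopy argument then passes from Theorem D to regularity.

Counting points in these parallelepipeds is classical in Ehrhart theory. Weighting the simplices of a regular triangulation by their volumes is also familiar from the initial terms of toric Chow forms [KSZ].

## 2. An exchange argument

A *word* is a finite multiset of elements of $A$, called its *letters*. We write $\Sigma m$ for the sum of a word $m$. Words with the same sum have the same length, so each $x\in B$ is the sum of only finitely many words.

Fix $v\in A$. Choose a generic function $\omega:A\to\mathbb R$ very close to the function that is $-1$ at $v$ and $0$ elsewhere. The *cost* $\omega(m)$ of a word is the sum of $\omega$ over its letters.

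For each basis $\sigma\subset A$ of $\mathbb R^{d+1}$, let $f_\sigma$ be the linear function that agrees with $\omega$ on $\sigma$. Let $\mathcal T$ be the set of bases $\sigma$ such that
$$f_\sigma(a)<\omega(a)\qquad\text{for all }a\in A\setminus\sigma.\tag{2}$$
These are the maximal simplices of the regular triangulation of $P$ defined by $\omega$ [St, Ch. 8]. With $D_\sigma=|\det\sigma|$, we therefore have
$$\sum_{\sigma\in\mathcal T}D_\sigma=D.$$
Every $\sigma\in\mathcal T$ contains $v$. Otherwise $f_\sigma(v)$ would be close to $0$, contradicting (2).

**Proposition 1.** *Let $m$ be a word not containing $v$. Suppose that $\Sigma m-tv\in C$, where either $t>D-1$, or $t=D-1$ and $v\in V$. Then some subword of $m$ with at most $D$ letters can be replaced by a word with the same sum and strictly smaller cost.*

*Proof.* **Step 1: states.** Choose $\theta\in\mathbb R^{d+1}$ whose coordinates in every basis $\sigma\in\mathcal T$ are all irrational. Every point of $\theta+\Lambda$ then has the same property. Put
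$$Q_\sigma=(\theta+\Lambda)\cap\Bigl\{\sum_{s\in\sigma}t_s s:\ 0<t_s<1\Bigr\}.$$
This set contains one point from each coset of $\mathbb Z\sigma$ in $\theta+\Lambda$, so $|Q_\sigma|=D_\sigma$. The sets $Q_\sigma$ are disjoint, because the cones over the simplices have disjoint interiors. Their union $Q$ has exactly $D$ elements, which we call *states*. For $\rho\in Q_\sigma$, put $\phi(\rho)=f_\sigma(\rho)$.

**Step 2: addition with carry.** Let $\rho=\sum_{s\in\sigma}t_s s\in Q_\sigma$ and $a\in A\setminus\sigma$. The point $\rho+a$ lies in $\theta+\Lambda$ and in the cone over some $\sigma'\in\mathcal T$. Split its coordinates in the basis $\sigma'$ into fractional and integer parts. This gives a state $\rho'\in Q_{\sigma'}$ and a possibly empty word $\beta$, with letters in $\sigma'$, such that
$$\rho+a=\rho'+\Sigma\beta.\tag{3}$$
The set $\sigma\cup\{a\}$ has $d+2$ elements, so it is not contained in $\sigma'$. Since all $t_s$ are positive, (2) gives
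$$\phi(\rho')+\omega(\beta)=f_{\sigma'}(\rho+a)<\sum_{s\in\sigma}t_s\,\omega(s)+\omega(a)=\phi(\rho)+\omega(a).\tag{4}$$

**Step 3: pigeonhole and Hall's theorem.** Form a bipartite graph between the states and the letters of $m$, treating repeated letters as different vertices. Join $\rho\in Q_\sigma$ to every letter that is not in $\sigma$.

Suppose some matching covers all the states, and let $a(\rho)$ be the letter matched to $\rho$. Applying (3) with $a=a(\rho)$ defines a map $\rho\mapsto\rho'$ from the finite set $Q$ to itself. This map has a cycle. Sum (3) and (4) around the cycle. The states and their $\phi$-values cancel. The letters $a(\rho)$ on the cycle form a subword of $m$ of length at most $D$. The union of the corresponding words $\beta$ has the same sum and smaller cost, as required.

It remains to show that such a matching exists. Suppose it does not. By Hall's theorem, some nonempty set $Z$ of states has fewer than $|Z|$ neighbours. Put
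$$\mathcal Z=\{\sigma\in\mathcal T:Q_\sigma\cap Z\ne\emptyset\},\qquad W=\bigcap_{\sigma\in\mathcal Z}\sigma,\qquad E=\sum_{\sigma\in\mathcal Z}D_\sigma.$$
The neighbours of $Z$ are exactly the letters of $m$ outside $W$. If there are $r$ of them, then
$$r\le E-1,\qquad 1\le E\le D.\tag{5}$$

**Step 4: a volume inequality.** For $\sigma\in\mathcal T$, the face with vertex set $\sigma\setminus\{v\}$ lies in the boundary of $P$. Otherwise it would belong to a second maximal simplex, which would contain $v$ and hence equal $\sigma$.

Define the linear function
$$\delta_\sigma(y)=\pm\det(\sigma\setminus\{v\},\,y),$$
with the sign chosen so that $\delta_\sigma(v)=D_\sigma$. By the previous paragraph, $\delta_\sigma\ge0$ on $C$.

For $a\in A$, the number $\delta_\sigma(a)$ is the normalized volume of the pyramid with apex $a$ and base $\operatorname{conv}(\sigma\setminus\{v\})$. For fixed $a$, these pyramids lie in $P$ and have disjoint interiors. Indeed, the ray from $a$ through an interior point of a pyramid leaves $P$ at a relative interior point of its base. Distinct bases have disjoint relative interiors.

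Hence $\ell=\sum_{\sigma\in\mathcal Z}\delta_\sigma$ satisfies
$$\ell\ge0\text{ on }C,\qquad \ell\le D\text{ on }A,\qquad \ell=0\text{ on }W\setminus\{v\},\qquad \ell(v)=E.$$
Since $\Sigma m-tv\in C$ and $v$ is not a letter of $m$, these properties and (5) give
$$tE\le\ell(\Sigma m)\le rD\le(E-1)D\le(D-1)E.\tag{6}$$
This is a contradiction if $t>D-1$.

Suppose that $t=D-1$ and $v\in V$. Then equality holds throughout (6). So $E=D$, $r=D-1\ge1$, and $\ell(a)=D$ for some letter $a\ne v$. The pyramids with apex $a$ are closed and have total volume $D$, so they cover $P$. But they all lie in $\operatorname{conv}(A\setminus\{v\})$, which does not contain the vertex $v$. This is again a contradiction. ∎

## 3. Proof of Theorem D

For a positive integer $t$, let $(\mathrm E_t)$ be the statement

> for all $v\in V$ and $x\in B$, if $x-tv\in C$ then $x-v\in B$.

Clearly $(\mathrm E_t)$ implies $(\mathrm E_{t'})$ for $t'\ge t$. Part 1 of Theorem D is $(\mathrm E_g)$.

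**Proof of $(\mathrm E_{D-1})$.** Given $v$ and $x$, take $\omega$ as in Section 2. Choose a word $m$ of least cost with sum $x$. By Proposition 1, $m$ contains $v$. Thus $x-v\in B$. ∎

**Proof of part 2.** Let $u,w$ be words with the same sum $x$, and suppose that $w$ contains some $v\in A$ more than $D$ times. We show that $X^u-X^w\in\mathfrak mI$.

Call two words with sum $x$ *adjacent* if they share a letter. The binomial of two adjacent words lies in $\mathfrak mI$, so it suffices to join $u$ to $w$ by a path.

Take $\omega$ as in Section 2, and let $m$ have least cost in the connected component of $u$. If $m$ did not contain $v$, Proposition 1 with $t=D$ would give a cheaper word. That word would be adjacent to $m$, because $m$ has more than $D$ letters. So $m$ contains $v$, and $m$ is equal or adjacent to $w$. ∎

To finish part 1 we must prove $(\mathrm E_{4e})$, where $e=D-c$. The rest of this section is needed only for the term $4(D-c)$ in $g$.

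### Lawrence prisms

We call $P$ a *Lawrence prism* if, for some identification $\Lambda\cong\mathbb Z^d\times\mathbb Z$, it is the convex hull of the points $(\mathbf e_j,0)$ and $(\mathbf e_j,L_j)$, $1\le j\le d$. Here the $\mathbf e_j$ are the standard basis vectors and the $L_j$ are nonnegative integers. In this case $D=\sum_j L_j$.

As in [GW, §3], we gain the codimension by applying the pigeonhole principle only to points missing from $A$.

**Lemma 2.** *If $P$ is a Lawrence prism, then $(\mathrm E_e)$ holds.*

*Proof.* The lattice points of $P$ are the points $(\mathbf e_j,k)$ with $0\le k\le L_j$. We say that such a point has *row* $j$, *height* $k$ and *room* $L_j-k$. Both ends of each row lie in $A$. There are $D+d$ lattice points, so exactly $D+d-n=e-1$ of them are missing from $A$. Also
$$C=\Bigl\{(\alpha,k):\ \alpha\ge0,\ \ 0\le k\le\sum_j\alpha_jL_j\Bigr\}.$$
We may permute the rows, and we may apply the involution $(\alpha,k)\mapsto(\alpha,\sum_j\alpha_jL_j-k)$. So we may assume that $v=(\mathbf e_1,0)$.

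Let $m$ be a word with sum $x$, where $x-ev\in C$. We may assume that $m$ does not contain $v$. It has at least $e$ letters in row $1$. Select $e$ of them, with heights $k_1,\dots,k_e>0$, and list the other letters as $b_1,\dots,b_r$. The last inequality defining $C$, applied to $x-ev$, says that
$$k_1+\dots+k_e\le\sum_{i=1}^r\operatorname{room}(b_i).$$

Raise $b_1$ one unit at a time to the top of its row, then raise $b_2$, and so on. Let $M(t)$ be the multiset obtained from $b_1,\dots,b_r$ after $t$ unit steps. At most one of its members is missing from $A$, namely the one being raised. Consider the times $t_j=k_1+\dots+k_j$ for $1\le j\le e$.

Suppose some $M(t_j)$ has all its members in $A$. Replace $b_1,\dots,b_r$ by $M(t_j)$, and replace each of the first $j$ selected letters by $v$. The result is a word with sum $x$ that contains $v$.

Otherwise each of the $e$ multisets $M(t_j)$ contains a missing point. So the same missing point occurs at two times $t_j<t_l$. It arises from letters $b_p$ and $b_q$ in the same row, with $p<q$. The steps that finish raising $b_p$ from this point, together with those that raise $b_q$ to it, number exactly $\operatorname{room}(b_q)$. Therefore
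$$k_{j+1}+\dots+k_l=t_l-t_j=\sum_{p<i\le q}\operatorname{room}(b_i).$$
In the original word $m$, raise $b_{p+1},\dots,b_q$ to the tops of their rows, and replace each selected letter numbered $j+1,\dots,l$ by $v$. Again we obtain a word with sum $x$ that contains $v$. ∎

### The remaining polytopes

Let $1+h_1z+\dots+h_sz^s$, with $h_s\ne0$, be the Ehrhart $h^*$-polynomial of $P$. Its coefficients are nonnegative and sum to $D$, and $h_1=|P\cap\mathbb Z^d|-d-1\ge c$. Hence
$$e\ge1+h_2+\dots+h_s.$$
We use three known results.

- If $s\ge3$ and the lattice points of $P$ affinely generate $\mathbb Z^d$, as they do here, then $h_1\le h_2$ (Hofscheier, Katthän and Nill [HKN, main theorem]). This gives $D-1\le2e$.
- If $s=2$, then either $h_1\le3h_2+3$ or $(h_1,h_2)=(7,1)$ (Treutlein [Tr]). This gives $D-1\le4(h_2+1)\le4e$.
- If $s\le1$, then $P$ is a Lawrence prism or an iterated lattice pyramid over twice the standard triangle (Batyrev and Nill [BN, Theorem 2.5]). In the latter case $D-1=3\le4e$.

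Thus either $D-1\le4e$ or $P$ is a Lawrence prism. So $(\mathrm E_{4e})$ follows from $(\mathrm E_{D-1})$ or from Lemma 2. This completes the proof of Theorem D. ∎

## 4. Proof of Theorem A

For $b\in B$, consider the simplicial complex
$$\Delta_b=\{F\subseteq A:\ b-\Sigma F\in B\}.$$
The Koszul complex gives the standard formula [MS, Ch. 9]
$$\operatorname{Tor}_i^S(R,K)_b\cong\widetilde H_{i-1}(\Delta_b;K).$$
We show that this group vanishes whenever $i\ge1$ and
$$|b|-i\ge(d+1)g.\tag{7}$$
It then follows that $\operatorname{reg}R\le(d+1)g-1$. Since $\operatorname{reg}I=\operatorname{reg}R+1$, this proves Theorem A.

Let $\Gamma\subseteq\Delta_b$ consist of the faces with at most $i$ elements. The map $\widetilde H_{i-1}(\Gamma)\to\widetilde H_{i-1}(\Delta_b)$ is onto. So it suffices to show that the inclusion $\|\Gamma\|\to\|\Delta_b\|$ of geometric realizations is null-homotopic. We realize a complex as the set of probability vectors on $A$ whose support is a face.

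**A map from a convex set.** The cone $C$ is defined by finitely many linear inequalities with integer coefficients. So there is $\varepsilon\in(0,1)$ such that
$$z\in\Lambda\ \text{ and }\ z+\varepsilon\,\Sigma V\in C\quad\Longrightarrow\quad z\in C.\tag{8}$$

Fix a triangulation of $P$ with vertex set $V$. Coordinates in its cones give continuous functions $\lambda_v:C\to\mathbb R_{\ge0}$ with
$$y=\sum_{v\in V}\lambda_v(y)\,v.$$
At most $d+1$ of them are nonzero at any point. Consider the nonempty convex set
$$Y=\{y\in C:\ b-y\in C,\ \ |y|\ge|b|-i\}.$$
For $y\in Y$, (7) shows that some $\lambda_v(y)$ is at least $g$. Let $q(y)$ be the probability vector proportional to
$$\bigl(\max\{0,\lambda_v(y)-g+\varepsilon\}\bigr)_{v\in V}.$$
It depends continuously on $y$, and its support is $G(y)=\{v\in V:\lambda_v(y)>g-\varepsilon\}$.

**Claim.** *If $F\in\Delta_b$, $y\in Y$ and $b-\Sigma F-y\in C$, then $F\cup G(y)\in\Delta_b$.*

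We add the elements of $G(y)\setminus F$ one at a time. Suppose that $G'\subseteq G(y)\setminus F$ has been added, so that $x=b-\Sigma F-\Sigma G'\in B$. Let $v$ be the next element. Then
$$x-gv=(b-\Sigma F-y)+(y-\Sigma G'-gv).$$
The first bracket lies in $C$. Since $g\ge1$, the second is a linear combination of $V$ with all coefficients greater than $-\varepsilon$. By (8), $x-gv\in C$. By Theorem D, $x-v\in B$, so $v$ can be added. This proves the claim.

Taking $F=\emptyset$ shows that $q$ maps $Y$ into $\|\Delta_b\|$.

**The homotopy.** Put $\eta=1/(i+1)$. For $\xi\in\|\Gamma\|$, define
$$y(\xi)=b-\sum_{a\in A}\min\{1,\xi_a/\eta\}\,a.$$
The support of $\xi$ is a face of $\Delta_b$ with at most $i$ elements, so $y(\xi)\in Y$.

Some $\xi_a$ is at least $1/i>\eta$. So we may let $p(\xi)$ be the probability vector proportional to $\bigl(\max\{0,\xi_a-\eta\}\bigr)_{a\in A}$. Its support is $F(\xi)=\{a:\xi_a>\eta\}$. Both $y(\xi)$ and $p(\xi)$ are continuous in $\xi$.

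Since $F(\xi)\subseteq\operatorname{supp}\xi$, the segment from $\xi$ to $p(\xi)$ lies in $\|\Delta_b\|$. Moreover,
$$b-\Sigma F(\xi)-y(\xi)=\sum_{a\notin F(\xi)}(\xi_a/\eta)\,a\in C.$$
By the claim, the segment from $p(\xi)$ to $q(y(\xi))$ also lies in $\|\Delta_b\|$.

These two straight-line homotopies join the inclusion to the map $\xi\mapsto q(y(\xi))$. That map factors through the convex set $Y$, so it is null-homotopic. ∎

## 5. Proof of Theorem B

For $A'\subseteq A$, let $D(A')$ be the normalized volume of $\operatorname{conv}A'$ with respect to its own lattice $\mathbb ZA'$. Set $D(\emptyset)=1$. Adjoining a vector outside the linear span of $A'$ forms a lattice pyramid, and does not change this number.

Suppose an element of $A$ occurs in no linear relation. Deleting it changes neither $D$ nor $\operatorname{reg}I$, because $I$ has generators that do not involve its variable. So Theorem B follows from Theorem A and the next lemma.

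**Lemma 3.** *If every element of $A$ occurs in a linear relation, then $\operatorname{rank}A\le2D(A)-1$.*

*Proof.* We use induction on $|A|$. Pick $a\in A$. Let $A'$ be the set of elements that occur in relations among $A\setminus\{a\}$. Put $J=A\setminus A'$ and $D'=D(A')$.

Choose an integer relation $z$ whose coefficient $z_a$ is positive and as small as possible. Every integer relation is an integer multiple of $z$ plus a relation supported on $A'$. Hence $z_j\ne0$ for all $j\in J$, and the restriction to $J$ of any real relation is proportional to $z|_J$.

Fix $j\in J$. Every relation among $A\setminus\{j\}$ is supported on $A'$, so $A\setminus\{j\}$ is an iterated pyramid over $A'$. It generates a sublattice of index $|z_j|$ in $\mathbb ZA$. Therefore
$$\operatorname{rank}A=\operatorname{rank}A'+|J|-1,$$
and $P_j=\operatorname{conv}(A\setminus\{j\})$ has normalized volume $|z_j|D'$ with respect to $\mathbb ZA$.

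If $j\ne k$ and $z_j,z_k$ have the same sign, then $P_j$ and $P_k$ have disjoint interiors. Indeed, a common interior point would be a strictly positive combination of $A\setminus\{j\}$, and also of $A\setminus\{k\}$. The difference would be a relation with opposite signs at $j$ and $k$, which is impossible. Taking the more frequent sign, we obtain
$$D\ge\lceil|J|/2\rceil\,D'.\tag{9}$$

If $A'=\emptyset$, this gives $\operatorname{rank}A=|J|-1\le2D-1$.

Otherwise $D'\ge2$, and $\operatorname{rank}A'\le2D'-1$ by induction. It then suffices to show that
$$|J|-1\le2(D-D').$$
For $|J|=1$ this follows from (9). For $|J|\ge3$, (9) gives $2(D-D')\ge4(\lceil|J|/2\rceil-1)\ge|J|-1$.

For $J=\{j,k\}$ we need $D>D'$. If $D=D'$, then $P_j=P=P_k$. But $k$ is an apex of $P_j$, hence a vertex of $P$, and so $k\notin P_k$. This is a contradiction. ∎

## 6. Proof of Theorem C

Let $k\ge(d+1)g-1$. By Theorem A, $k\ge\operatorname{reg}R$, so $H^i_{\mathfrak m}(R)_k=0$ for all $i\ge1$. Also $H^0_{\mathfrak m}(R)=0$, because $R$ is a domain of positive dimension.

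We have $|kA_0|=\dim_KR_k$. By the Grothendieck–Serre formula, this differs from the Hilbert polynomial at $k$ by
$$\sum_i(-1)^i\dim_KH^i_{\mathfrak m}(R)_k=0.$$
This proves the bound on $N_{\rm Kh}$.

In (1), the left side is always contained in the right side. Conversely, let $u$ lie in the right side, and put $x=(u,k)$. Then $x\in B-\mathbb Nv$ for every $v\in V$. So the monomial with exponent $x$ lies in every localization $R[X_v^{-1}]$.

Every element of $A$ has a positive multiple in $\mathbb NV$. Hence the variables $X_v$, $v\in V$, generate an $\mathfrak m$-primary ideal of $R$. Their Čech complex gives
$$H^1_{\mathfrak m}(R)=\Bigl(\bigcap_{v\in V}R[X_v^{-1}]\Bigr)\Big/R.$$
This module vanishes in degree $k$, so $x\in B$. That is, $u\in kA_0$, which proves the bound on $N_{\rm Str}$. ∎

## References

- [BM] D. Bayer, D. Mumford, What can be computed in algebraic geometry?, in *Computational Algebraic Geometry and Commutative Algebra*, Cambridge Univ. Press, 1993.
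- [BN] V. Batyrev, B. Nill, Multiples of lattice polytopes without interior lattice points, *Mosc. Math. J.* 7 (2007).
- [CG] M. Curran, L. Goldmakher, Khovanskii's theorem and effective results on sumset structure, *Discrete Analysis* 2021:27.
- [CH] G. Caviglia, K. Hilmer, Bounds for regularity of toric varieties in terms of multiplicity, arXiv:2610.03368.
- [EG] D. Eisenbud, S. Goto, Linear free resolutions and minimal multiplicity, *J. Algebra* 88 (1984).
- [GGG] I. García-Marco, P. Gimenez, M. González-Sánchez, Castelnuovo–Mumford regularity of toric varieties with at most one singular point, arXiv:2603.18162.
- [GLP] L. Gruson, R. Lazarsfeld, C. Peskine, On a theorem of Castelnuovo, and the equations defining space curves, *Invent. Math.* 72 (1983).
- [GS] A. Granville, G. Shakan, The Frobenius postage stamp problem, and beyond, *Acta Math. Hungar.* 161 (2020).
- [GShW] A. Granville, G. Shakan, A. Walker, Effective results on the size and structure of sumsets, *Combinatorica* 43 (2023).
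- [GSmW] A. Granville, J. Smith, A. Walker, Improved stability for the size and structure of sumsets, *Combinatorial Theory* 5 (2025).
- [GW] A. Granville, A. Walker, A tight structure theorem for sumsets, *Proc. Amer. Math. Soc.* 149 (2021).
- [HH] J. Herzog, T. Hibi, Castelnuovo–Mumford regularity of simplicial semigroup rings with isolated singularity, *Proc. Amer. Math. Soc.* 131 (2003).
- [HKN] J. Hofscheier, L. Katthän, B. Nill, Spanning lattice polytopes and the uniform position principle, arXiv:1711.09512.
- [HS] L. T. Hoa, J. Stückrad, Castelnuovo–Mumford regularity of simplicial toric rings, *J. Algebra* 259 (2003).
- [Kh] A. G. Khovanskii, Newton polyhedron, Hilbert polynomial, and sums of finite sets, *Funct. Anal. Appl.* 26 (1992).
- [KSZ] M. Kapranov, B. Sturmfels, A. Zelevinsky, Chow polytopes and general resultants, *Duke Math. J.* 67 (1992).
- [MP] J. McCullough, I. Peeva, Counterexamples to the Eisenbud–Goto regularity conjecture, *J. Amer. Math. Soc.* 31 (2018).
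- [MS] E. Miller, B. Sturmfels, *Combinatorial Commutative Algebra*, Springer, 2005.
- [PS] I. Peeva, B. Sturmfels, Syzygies of codimension 2 lattice ideals, *Math. Z.* 229 (1998).
- [St] B. Sturmfels, *Gröbner Bases and Convex Polytopes*, Amer. Math. Soc., 1996.
- [Tr] J. Treutlein, Lattice polytopes of degree 2, *J. Combin. Theory Ser. A* 117 (2010).
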